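\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\hb}{\hbar}
\newcommand{\ep}{\epsilon}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\br}{{\bf r}}
\newcommand{\by}{{\bf y}}
\newcommand{\bp}{{\bf p}}
\newcommand{\Res}{\mathop{\rm Res}}
\newcommand{\pf}{\noindent{\bf \underline{Proof.}}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem{fact}[defn]{Fact}
\newtheorem{prop}[defn]{Proposition}

\begin{document}

\title{Resumming the Ohtsuki Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ohtsuki series of the homology spheres obtained by $1/n$
surgery on a knot. At highest order in $n$, its Borel transform has poles
given by the roots of the Alexander polynomial. We sum all the lower orders.
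When the roots are simple and $|n|$ is large, these move each pole exactly to
the Chern--Simons invariant of an irreducible flat $SL(2,\C)$ connection. This
proves the resurgence conjecture in a region containing on the order of
$\sqrt{|n|}$ singularities, for manifolds which are hyperbolic whenever the
knot is. It also gives the exact growth rate of their Ohtsuki invariants.
\end{abstract}

\section{Introduction.}

Invariants of finite type are easy to define and hard to interpret.
Kricker, Spence and Aitchison \cite{KSA} expanded an arbitrary Vassiliev
invariant in the order of a cabling, and proved that the top coefficient is a
polynomial in the Conway coefficients. They closed by asking what topology is
contained in the lower coefficients.

For the invariants coming from $sl(2)$, the colour serves as the order of
cabling, and the shape of the lower coefficients is known. Write $J_N$ for the
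$N$-coloured Jones polynomial of a knot $K$, $\Delta$ for its symmetric
Alexander polynomial, and $q=e^\hb$.

\begin{theorem}[\cite{BNG,Ro2}]\label{mmr}
There are polynomials $P_k\in\Q[x+x^{-1}]$, with $P_0=1$, such that
$J_N=Z(e^{N\hb},\hb)$ in $\Q[[\hb]]$, where
\[
Z(x,\hb)=\sum_{k\geq0}Z_k(x)\hb^k,\qquad Z_k=\frac{P_k(x)}{\Delta(x)^{2k+1}} .
\]
\end{theorem}

Chern--Simons theory suggests that the meaning of the lower orders appears
when they are all taken together. The prediction is cleanest for an integral
homology sphere $Y$. Its Ohtsuki series $\tau(Y)=\sum\tau_k\hb^k$ \cite{O1} has
coefficients of finite type \cite{KS}, which grow at most like $C^kk!$
\cite{GL}. The {\bf resurgence conjecture} \cite{Ga,Wi,GMP} says that the Borel
transform of this series can be continued analytically, and that its
singularities are Chern--Simons invariants of flat $SL(2,\C)$ connections on
$Y$.

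This is known for Seifert manifolds, where there are closed formulas
\cite{LR,AM}. For hyperbolic manifolds there is strong numerical evidence
\cite{Wh,CDGG}, and the relevance of the Alexander roots to surgeries has been
recognised since the heuristic work of Rozansky \cite{Ro1}. We know of no
earlier proof locating a singularity for a hyperbolic $Y$.

Let $Y_n$ be the result of $1/n$ surgery on $K$. Multiply its Ohtsuki series by
an elementary factor, and form the Borel transform:
\[
q^{(n+1/n)/4}\sinh(\hb/2)\,\tau(Y_n)=\sum_{k\geq1}I_k\hb^k,\qquad
\hat I=\sum_{k\geq1}\frac{I_k\,\xi^{k-1/2}}{\Gamma(k+\frac12)} .
\]
We regard $\hat I$ as a function of $u=2\sqrt n\,\xi^{1/2}$. By a {\bf zero} we
mean a solution $v\in\C$ of $\Delta(e^v)=0$. At highest order in $n$ only $Z_0$
contributes, and $\hat I$ has poles at the zeros. We will prove the following
about the sum of all orders.

\begin{theorem}\label{main}
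Let $K$ be a knot whose Alexander polynomial has no repeated root, and let
$R>0$. There is $c>0$ such that the following hold for all large $|n|$.
\begin{enumerate}
\item To each zero $v$ with $|v|<2c\sqrt{|n|}$ there correspond an irreducible
representation $\rho_v:\pi_1(Y_n)\to SL(2,\C)$ and a number $\xi_v$ with
\[
\xi_v=\frac{v^2}{4n}\bigl(1+O(1/n)\bigr),\qquad
\xi_v\equiv4\pi^2\,cs(\rho_v)\pmod{4\pi^2}.
\]
Write $u_v$ for the solution of $u^2=4n\xi_v$ near $v$.
\item $\hat I$ continues analytically along every path in the rectangle
$|{\rm Re}\,u|<R$, $|{\rm Im}\,u|<c\sqrt{|n|}$ which avoids the points $u_v$.
\item Near each $u_v$ in the rectangle, every branch of $\hat I$ has the form\[
\frac{C_v}{\xi-\xi_v}+\varphi_v\log(\xi-\xi_v)+\mbox{\rm(holomorphic)},
\]
where $\varphi_v$ is holomorphic on the whole rectangle, and
\[
C_v=\frac{\sinh(v/2)\sinh(v/2n)}{\sqrt{\pi n}\;e^v\Delta'(e^v)}
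\bigl(1+O(v/n)\bigr)\neq0 .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{growth}
If moreover $\Delta\neq1$, then for all large $|n|$ the series $\tau(Y_n)$
diverges, and
\[
\limsup_{k\to\infty}|\tau_k/k!|^{1/k}=\frac1{\min_v|\xi_v|}.
\]
\end{corollary}

So the finite type invariants of $Y_n$ determine these Chern--Simons
invariants exactly. If $K$ is hyperbolic, so is $Y_n$ for large $|n|$, by
Thurston's surgery theorem. We stress that Theorem \ref{main} is not the whole
conjecture: it concerns large surgeries, and a bounded part of the Borel plane.

In section 2 we recall the surgery formula and write $\hat I$ as a series of
integrals of the $Z_k$. Section 3 sets up a formal Gaussian integral, with
estimates. In section 4 we express $Z$ as such an integral and compute its
residues. Part 1 of the theorem is deduced there from a lemma on critical
points. Section 5 passes to the Borel plane and completes the proof. The lemma
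is proved in section 6, and we end with some questions.

\section{The Surgery Formula.}

Knots are zero-framed, $J_N=1$ for the unknot, and $J_2=q+q^3-q^4$ for the
right-handed trefoil. The Ohtsuki series is written in the same variable $q$,
so that $\tau_1$ is $-6$ times the Casson invariant. The manifold $Y_n$ is the
filling along $\mu\lambda^n$, where $\mu,\lambda$ are the meridian and
longitude. Put
\[
F=\sum_{k\ge0} F_k(u,\ep)\hb^k=\sinh(u/2)\sinh(\ep u/2)\,Z(e^u,\hb).
\]
Each $F_k$ is even in $u$ and vanishes at $u=0$.

\begin{fact}[\cite{Ro1}; see also \cite{BNL,O2}]\label{surg}
The series $\sum I_k\hb^k$ is the formal average of $F$, at $\ep=1/n$, against
the Gaussian $e^{-u^2/4n\hb}$. That is, it is obtained by the substitution
\[
u^{2j}\longmapsto\frac{\Gamma(j+\frac12)}{\Gamma(\frac12)}\,(4n\hb)^j .
\]
\end{fact}

Like cabling, this rule weights a term by a power of $n$ which grows with its
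degree in the colour. Put $t=u^2/4$ and $t'=u'^2/4$, and define
\begin{equation}\label{B}
{\cal B}(u,\ep)=\frac{2F_0(u,\ep)}{u}+\sum_{k\geq1}\ep^k\int_0^u
\frac{(t-t')^{k-1}}{(k-1)!}\,F_k(u',\ep)\,du' .
\end{equation}
The $k$-th term is $\ep^k$ times a $k$-fold primitive, in the variable $t$, of
$F_k\,du/dt$.

\begin{lemma}\label{borel}
$\sqrt{\pi/n}\;\hat I={\cal B}(u,1/n)$ as power series in $u$.
\end{lemma}
\pf By Fact \ref{surg} and Euler's beta integral, a monomial $u^{2j}\hb^k$ of
$F$ contributes $2u^{2j-1}\xi^k\,\Gamma(j+\frac12)/\Gamma(j+k+\frac12)$ to each
side. \eop

We compute Chern--Simons invariants, with values in $\C/{\bf Z}$, by the
following formula. It also fixes our sign convention.

\begin{fact}[\cite{KK1,KK2}]\label{kk}
Take a piecewise smooth path of $SL(2,\C)$ representations of the knot group,
in which $\mu\lambda^n$ and $\lambda$ are diagonal, with eigenvalues
$e^{2\pi i\alpha}$ and $e^{2\pi i\beta}$ on a common basis vector. Suppose that
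it runs from the trivial representation to $\rho$, and that $\alpha=0$ at both
ends. Then $\rho$ factors through $\pi_1(Y_n)$, and
$cs(\rho)=-2\int\beta\,d\alpha$.
\end{fact}

\section{A Gaussian Bracket.}

\begin{defn}
A {\bf symbol} is a series $\sum A_k\hb^k$ of holomorphic functions on a common
domain, with $|A_k|\leq C^{k+1}k!$ locally uniformly.
\end{defn}

Since $j!\,k!\leq(j+k)!$, the norm $\sum\|A_k\|\delta^k/k!$ is
submultiplicative. So products and exponentials of symbols are symbols.

Take two sets $\br,\by$ of $d$ variables each, and some parameters $\bp$. Give
$\br$ and $\hb$ degree 1, $\by$ degree 0, and $\bp$ degree 2. We work with
series whose part of each degree is a polynomial in $\br,\bp,\hb^{\pm1}$, with
coefficients that are power series in $\by$.

\begin{defn}
The {\bf bracket} is the degree-preserving map, linear over $\bp$ and
$\hb^{\pm1}$, given by
$\langle\br^\alpha f(\by)\rangle=\hb^{|\alpha|}\partial^\alpha f(0)$.
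\end{defn}

It is the formal integral against $e^{-\br\cdot\by/\hb}$. The next lemma is a
form of analytic stationary phase \cite{Sj}, adapted to this grading.

\begin{lemma}\label{phase}
Let $\Phi(\br,\by,\bp)$ be holomorphic near $0$ and lie in the ideal
$(\br)^2+(\bp)$, and let $A$ be a symbol near $0$. Then
$\Phi-\br\cdot\by$ has a unique critical point $(\br_*,\by_*)$ near $0$. It is
holomorphic in $\bp$ and vanishes at $\bp=0$. If $-S(\bp)$ is the critical
value, then
\[
\langle A\,e^{\Phi/\hb}\rangle=a(\bp,\hb)\,e^{-S(\bp)/\hb},
\]
where $a=\sum a_k\hb^k$ is a symbol near $\bp=0$. Moreover
$a_0=\chi(\bp)A_0(\br_*,\by_*,\bp)$, with $\chi(0)=1$. The estimates are locally
uniform in any further holomorphic parameter.
\end{lemma}
\pf At $\bp=0$ the equations $\by=\partial_\br\Phi$, $\br=\partial_\by\Phi$ have
linear part $\by=L\br$, $\br=0$, for some matrix $L$. So the implicit function
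theorem gives the critical point.

The bracket vanishes on the images of $\partial_\br-\by/\hb$ and
$\partial_\by-\br/\hb$. The operator
$T=\br_*\cdot(\partial_\br-\by/\hb)+\by_*\cdot(\partial_\by-\br/\hb)$ raises
degree, so $\langle e^Tf\rangle=\langle f\rangle$. Here
\[
e^Tf=e^{-(\br_*\cdot\by+\by_*\cdot\br+\br_*\cdot\by_*)/\hb}\,
f(\br+\br_*,\by+\by_*).
\]
Hence $\langle Ae^{\Phi/\hb}\rangle=e^{-S/\hb}\langle\tilde Ae^{\Psi/\hb}\rangle$,
where $\tilde A$ is the translate of $A$, the function $\Psi$ lies in
$(\br,\by)^2$, and $\Psi|_{\bp=0}$ lies in $(\br)^2$.

For a holomorphic function $f$, the coefficient of $\hb^k$ in
$\langle fe^{\Psi/\hb}\rangle$ is
\begin{equation}\label{coef}
\sum_{l\geq0}\frac1{l!}\sum_{|\alpha|=k+l}\alpha!\;
[\br^\alpha\by^\alpha]\,(f\Psi^l).
\end{equation}
Since $\Psi^l$ has order at least $2l$, this vanishes for $k<0$. For $k=0$ it is
$\chi(\bp)f(0,0,\bp)$, and $\chi(0)=1$ because at $\bp=0$ only $l\leq k$
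contributes.

Choose a radius $\varrho'$ for the $\by$, then a much smaller radius $\varrho$
for the $\br$, and then a radius for $\bp$, so that
$|\Psi|\leq\varrho\varrho'/4$ on the polydisc. There are at most $2^{j+d}$
multi-indices with $|\alpha|=j$, and $\alpha!\leq j!$ for each. Cauchy's
inequality bounds (\ref{coef}) by
\[
2^d\|f\|\Bigl(\frac2{\varrho\varrho'}\Bigr)^{k}\sum_l\frac{(k+l)!}{l!\,2^l}
=2^{d+1}\|f\|\Bigl(\frac4{\varrho\varrho'}\Bigr)^{k}k!\,.
\]
Applying this to the coefficients of $\tilde A$ shows that $a$ is a symbol. \eop

\section{The Lower Orders and their Residues.}

We begin with a version of Rozansky's description of $Z$ as a perturbed Burau
determinant \cite{Ro2}. The weights are those of \cite{Big}, and the use of
MacMahon's theorem follows \cite{HL}.

Present $K$ as the closure of an upward braid with $m\geq2$ strands and writhe
$w$, and put $\gamma=(w-m+1)/2$. The crossings cut the diagram into
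{\bf segments}. Let $e_0$ be the segment which closes the leftmost strand. At a
crossing of sign $\nu=\pm1$, call the incoming over and under segments $1$ and
$2$, and the outgoing over and under segments $3$ and $4$. Draw three
{\bf arrows}: $1\to3$, $1\to4$ and $2\to4$.

\begin{defn}
A {\bf state} gives each arrow a non-negative integer, so that at each segment
the incoming and outgoing arrows have the same total, called its label, and so
that $e_0$ has label $0$. If $i,k,j$ are the integers on $1\to3$, $1\to4$,
$2\to4$, the {\bf weight} of the state is
\begin{equation}\label{W}
W=\prod_{\rm crossings}\binom{i+k}{k}_{q^{-\nu}}(xq^{-j-1})^{\nu i}
\prod_{l=1}^k\bigl(1-(xq^{-j-l})^\nu\bigr),
\end{equation}
where the first factor is a Gaussian binomial. Let $\kappa$ be the sum of the
labels of the closing arcs.
\end{defn}

\begin{lemma}\label{state}
$Z=(x/q)^\gamma\sum_{\rm states}q^\kappa W$ in $\Q[[x-1,\hb]]$.
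\end{lemma}
\pf Following the knot from $e_0$ shows that a state is determined by its
integers $k$. Its weight lies in $(x-1,\hb)^{\sum k}$, so the sum converges. It
suffices to show that it equals $J_N$ when $x=q^N$.

Put $\theta=q^{-1/2}$ and $[i]=(\theta^i-\theta^{-i})/(\theta-\theta^{-1})$. Take
the basis ${\sf e}_0,\ldots,{\sf e}_{N-1}$ with
$H{\sf e}_i=(N-1-2i){\sf e}_i$, $X_+{\sf e}_i=[i]{\sf e}_{i-1}$ and
$X_-{\sf e}_i=[N-1-i]{\sf e}_{i+1}$. The braiding is the flip composed with
\[
\theta^{H\otimes H/2}\sum_k\theta^{k(k-1)/2}\,
\frac{(\theta-\theta^{-1})^k}{[k]!}\,X_+^k\otimes X_-^k .
\]
Take the partial trace of the braid over the last $m-1$ factors, each weighted
by $\theta^H$. Its diagonal entry at ${\sf e}_0$, times
$\theta^{-w(N^2-1)/2}$, is $J_N$ \cite{KM,Ro2}.

On collecting powers of $\theta$, the matrix entry at a crossing becomes its
factor in (\ref{W}) times
$\theta^{\nu(N-1)^2/2+\Lambda({\rm out})-\Lambda({\rm in})}$, where
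\[
\Lambda(i_1,\ldots,i_m)=(N-1)\sum_l l\,i_l+\sum_{l<l'}i_li_{l'} .
\]
The terms $\Lambda$ cancel in the trace, and the remaining scalars give
$(x/q)^\gamma q^\kappa$. So $J_N$ is the sum over the states with all labels
less than $N$.

Every other state has weight zero. Indeed, follow the knot from $e_0$ to the
first place where the label rises from $j<N$ to $j+k\geq N$. There (\ref{W})
contains the factor with $j+l=N$, which vanishes. \eop

Take variables $r_\tau,y_\tau$ for each arrow $\tau$. Put
$\omega^0_{13}=x^\nu$, $\omega^0_{14}=1-x^\nu$, $\omega^0_{24}=1$, and
$\omega_\tau=\omega^0_\tau e^{y_\tau}$. Let $M$ be the matrix, indexed by the
segments other than $e_0$, with $M_{ee'}=\sum_{\tau:e\to e'}\omega_\tau$. Set
\[
D(x,\by)=\det(1-M).
\]
With $E(r)=(1-e^{-r})/r$ and $\phi(r)=\int_0^r\log E(\nu r')\,dr'$, define
\begin{align*}
G(\br,x)=\sum_{\rm crossings}\Bigl[\,&\phi(r_{13}+r_{14})-\phi(r_{13})
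-\phi(r_{14})-\nu\,r_{13}r_{24}\\
&+\int_{r_{24}}^{r_{24}+r_{14}}\log\frac{1-x^\nu e^{-\nu r}}{1-x^\nu}\,dr\,\Bigr].
\end{align*}
For $x\neq0,1$ this is holomorphic near $\br=0$ and lies in $(\br)^2$.

\begin{prop}\label{bracket}
There is a symbol $A(\br,x,\hb)$, defined near $\br=0$ for $x\neq0,1$, with
$A_0(0,x)=1$, such that
\[
Z=x^\gamma\,\bigl\langle A\,e^{G/\hb}/D\bigr\rangle .
\]
In particular $D(x,0)=x^\gamma\Delta(x)$. On any compact subset of $\C^*$ which
avoids the roots of $\Delta$, we have $|Z_k|\leq C^{k+1}k!$.
\end{prop}
\pf Let $W^0$ be the value of $W$ at $q=1$. Apply the Euler--Maclaurin formula
\[
\hb\sum_{l=1}^kg(l\hb)=\int_0^{k\hb}g+\sum_{j\geq1}\frac{B_j\hb^j}{j!}
\bigl(g^{(j-1)}(k\hb)-g^{(j-1)}(0)\bigr),\qquad B_1=\tfrac12,
\]
to $g=\log E(\nu r)$ and to $g=\log\frac{1-x^\nu e^{-\nu r}}{1-x^\nu}$. For a
state with integers ${\bf k}$ this gives
\[
q^{\kappa-\gamma}W=W^0\,A\,e^{G/\hb}\big|_{\br=\hb{\bf k}} .
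\]
Here $\log A$ is a symbol, by Cauchy's inequality and the boundedness of
$B_j/j!$. Hence so is $A$. Each coefficient of $Ae^{G/\hb}|_{\br=\hb{\bf k}}$ in
$\hb$ is a polynomial in ${\bf k}$ over $\Q[x^{\pm1},(1-x)^{-1}]$.

MacMahon's master theorem says that
$\sum_{\rm states}W^0e^{{\bf k}\cdot\by}=1/D$. This specialisation of the
formal identity is legitimate, because only finitely many states have a given
total on the arrows $1\to4$. Differentiating in $\by$, we get
$\sum W^0f(\hb{\bf k})=\langle f(\br)/D\rangle$ for every polynomial $f$. With
Lemma \ref{state}, this proves the formula.

Its constant term is $Z_0=x^\gamma/D(x,0)$, which identifies $D(x,0)$ by
Theorem \ref{mmr}. The bound follows from Lemma \ref{phase} away from $x=1$. It
extends across $x=1$ by the maximum principle, since the $Z_k$ are regular
there. \eop

Now fix a simple zero $v$, and write $u=v+s$ and $x=e^u$. Note that $e^v\neq1$,
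because $\Delta(1)=1$. Near the origin, the equation $D=0$ has a unique
solution $s=\sigma(\by)$, with $\sigma(0)=0$. Take parameters $\bp=(p,\ep)$, and
put
\begin{gather*}
{\cal Z}_v=\Res_{s=0}\ e^{-(ps+\ep s^2/4)/\hb}\,\sinh\frac{v+s}2\,
\sinh\Bigl(p+\frac{\ep s}2\Bigr)\,Z(e^{v+s},\hb)\,ds,\\
\Phi=G(\br,e^{v+\sigma(\by)})-p\,\sigma(\by)-\ep\,\sigma(\by)^2/4 .
\end{gather*}
Let $-S(p,\ep)$ be the critical value of $\Phi-\br\cdot\by$, and write
\[
s_*=\sigma(\by_*),\qquad \ell=p+\ep s_*/2 .
\]
Then $\partial S/\partial p=s_*$. When $p=0$ the origin is the critical point
for every $\ep$. So $s_*=O(p)$ and $S=O(p^2)$.

\begin{prop}\label{residue}
${\cal Z}_v=a(p,\ep,\hb)\,e^{-S(p,\ep)/\hb}$, where $a$ is a symbol near
$p=\ep=0$, and
\[
a_0=\frac{\sinh(v/2)\sinh\ell}{e^v\Delta'(e^v)}\bigl(1+O(|p|+|\ep|)\bigr).
\]
\end{prop}
\pf Insert Proposition \ref{bracket}, expanding $1/D$ in $\C((s))[[\by]]$. In
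each degree the bracket is a finite sum, so it commutes with the residue. Since
$D$ is $s-\sigma(\by)$ times a unit, the residue of $f(s)/D$ is the value of
$f/\partial_sD$ at $s=\sigma(\by)$. Thus ${\cal Z}_v$ is the bracket of
$e^{\Phi/\hb}$ times the symbol
\[
\frac{x^\gamma A}{\partial_sD}\,\sinh\frac{v+s}2\,
\sinh\Bigl(p+\frac{\ep s}2\Bigr)\Big|_{s=\sigma(\by)} .
\]
Now apply Lemma \ref{phase}. \eop

Up to sign, these data depend only on $e^v$. So the neighbourhood and the
constants may be chosen uniformly in $v$. The critical point has the following
meaning, which is established in section 6.

\begin{lemma}\label{flat}
There is a holomorphic family of $SL(2,\C)$ representations of the knot group,
defined for small $(p,\ep)$, in which $\mu$ and $\lambda$ are diagonal, with
eigenvalues $e^{-(v+s_*)/2}$ and $e^\ell$ on the second basis vector. For $p=0$
the representation is upper triangular.
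\end{lemma}

We define
\begin{equation}\label{xi}
\xi_v(\ep)=\ep v^2/4+S(\ep v/2,\ep),
\end{equation}
and we take $\xi_v=\xi_v(1/n)$ in Theorem \ref{main}.

\medskip
\noindent{\bf \underline{Proof of part 1 of Theorem \ref{main}.}}\
The estimate for $\xi_v$ follows from $S=O(p^2)$. Put $\ep=1/n$ and
$p_1=v/2n$, which are both small when $|n|$ is large. We build a path of
representations in three pieces.

First take the diagonal representations in which $\mu$ has eigenvalue
$e^{-u/2}$, with $u$ going from $0$ to $v$. Next scale up the off-diagonal
entries, to reach the triangular representation of Lemma \ref{flat} at $p=0$.
On both pieces $\lambda$ acts trivially. Finally follow the family of
Lemma \ref{flat} as $p$ goes from $0$ to $p_1$, and call the endpoint $\rho_v$.

On the last piece, $\mu\lambda^n$ has eigenvalue $e^{np-v/2}$, which is $1$ at
$p=p_1$. So in Fact \ref{kk} we have $2\pi i\alpha=np-v/2$ and
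$2\pi i\beta=\ell$, and
\[
-8\pi^2\int\beta\,d\alpha=2n\int_0^{p_1}\ell\,dp
=\int_0^{p_1}(2np+s_*)\,dp=np_1^2+S(p_1,\ep)=\xi_v .
\]
The representation $\rho_v$ is non-trivial on $\mu$, and $\pi_1(Y_n)$ is
perfect. So $\rho_v$ is irreducible. \eop

\section{The Borel Plane.}

Each term of (\ref{B}) is singular exactly at the zeros, to an order which
grows with $k$, and the series need not converge near them. We sum it away from
the zeros, subtract a model of the singularity, and fill in the holes by the
maximum principle.

\medskip
\noindent{\bf \underline{Proof of parts 2 and 3 of Theorem \ref{main}.}}\
The zeros form finitely many classes modulo $2\pi i$. So there is $\delta>0$,
depending only on $K$ and $R$, with the following property. For large $|n|$,
the rectangle of the theorem lies in a closed rectangle $\Omega$ on which
$|{\rm Re}\,u|\leq R+1$ and $|u|<2c\sqrt{|n|}$. Moreover the discs of radius
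$2\delta$ about the zeros miss each other, the origin and $\partial\Omega$.

Let $\Omega^\circ$ be $\Omega$ with the open discs of radius $\delta$ about the
zeros removed. Keeping $\Omega$ fixed, we now let $\ep$ be a complex variable
with $|\ep|<2/|n|$. Then $|\ep t|\leq2c^2$ on $\Omega$.

{\it Away from the zeros.} On $\Omega^\circ$ the point $e^u$ stays in a compact
set which is independent of $n$ and avoids the roots of $\Delta$. By
Proposition \ref{bracket}, $|F_k|\leq C^{k+1}k!$ there. The $k$-th integrand in
(\ref{B}), with its factor $\ep^k$, is therefore at most
$|\ep|\,kC^2(4c^2C)^{k-1}$. For small $c$ the series converges along every path
in $\Omega^\circ$. So ${\cal B}$ is holomorphic in $\ep$, and in $u$ on the
universal cover of $\Omega^\circ$.

{\it The models.} For a zero $v\in\Omega$, let $a_k(\ep)$ be the coefficients of
the symbol in Proposition \ref{residue}, at $p=\ep v/2$. Put $t_0=v^2/4$ and
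$t_v=\xi_v(\ep)/\ep$, and let $u_v(\ep)$ be the solution of $u^2/4=t_v$ near
$v$. These are holomorphic in $\ep$. We have $u_v=v(1+O(\ep))$, so
$|u_v-v|<\delta/2$ for large $|n|$. Define
\[
{\cal S}_v=\frac{2a_0}{u_v(u-u_v)}+\log(u-u_v)\sum_{k\geq1}\ep^ka_k\,
\frac{(t-t_v)^{k-1}}{(k-1)!}.
\]
Since $|a_k|\leq C^{k+1}k!$, the sum converges on all of $\Omega$ for small $c$.

{\it Comparison.} We claim that each Taylor coefficient of
${\cal B}-{\cal S}_v$ in $\ep$ is holomorphic at $u=v$, on every branch. Use $t$
as a local coordinate at $v$, and work modulo holomorphic germs. For
$k\in{\bf Z}$, let $\psi_k(t)$ be the class of $\partial_t^{-k}(t-t_0)^{-1}$.
Thus $\psi_k=(t-t_0)^{k-1}\log(t-t_0)/(k-1)!$ for $k\geq1$.

If $f(u)$ is meromorphic and
\[
\Res_{u=v}\,e^{-(t-t_0)/\eta}f\,du=\sum_{j\geq0}c_j\eta^{-j},
\]
then $f\,du/dt=\sum c_j\psi_{-j}$. Every $k$-fold primitive of it is then
$\sum c_j\psi_{k-j}$. So, order by order in $\ep$, the class of ${\cal B}$ is
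obtained from
\begin{equation}\label{sing}
\Res_{u=v}\,e^{-(t-t_0)/\eta}\sum_k\ep^k\eta^kF_k\,du
\end{equation}
by replacing each power $\eta^k$ with $\psi_k$.

Now $\ep(t-t_0)=ps+\ep s^2/4$ and $\ep u/2=p+\ep s/2$ when $p=\ep v/2$. So
(\ref{sing}) is ${\cal Z}_v$ evaluated at $p=\ep v/2$ and $\hb=\ep\eta$. This
substitution gives finitely many terms at each order in $\ep$, on both sides of
Proposition \ref{residue}, because each $Z_k$ has a pole of finite order and
$S=O(p^2)$. Hence (\ref{sing}) equals
\[
e^{-(t_v-t_0)/\eta}\sum_k\ep^ka_k\eta^k,\qquad t_v-t_0=O(\ep).
\]
Since $\partial_t\psi_k=\psi_{k-1}$, replacing $\eta^k$ with $\psi_k$ gives the
Taylor expansion of $\sum_k\ep^ka_k\,\psi_k(t-t_v+t_0)$. This is the class of
${\cal S}_v$, which proves the claim.

{\it Filling the holes.} Put ${\cal H}={\cal B}-\sum_{v\in\Omega}{\cal S}_v$. By
the claim, each Taylor coefficient of ${\cal H}$ in $\ep$ has no singularity in
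$\Omega$ on any branch. As $\Omega$ is simply connected, it is a holomorphic
function there. In particular ${\cal H}$ is single-valued on $\Omega^\circ$.

For $|\ep|<2/|n|$, the Taylor series of ${\cal H}$ converges uniformly on each
circle $|u-v|=\delta$. By the maximum principle it converges inside these
circles too. So ${\cal H}$ is holomorphic on $\Omega$.

Put $\ep=1/n$. By Lemma \ref{borel},
\[
\sqrt{\pi/n}\;\hat I={\cal H}+\sum_{v\in\Omega}{\cal S}_v .
\]
This gives the continuation and the form of the singularities. The residue in
the variable $\xi=t/n$ is $C_v=a_0/\sqrt{\pi n}$. Its stated value follows from
Proposition \ref{residue}, since $\ell=\frac v{2n}(1+O(1/n))$. \eop

\noindent{\bf \underline{Proof of Corollary \ref{growth}.}}\
Take $R>1+\min|v|$. By Theorem \ref{main}, the power series $\xi^{1/2}\hat I$
has radius of convergence $\min|\xi_v|$. This gives the formula with $I_k$ in
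place of $\tau_k$. A bound $O(k!\,\varrho^k)$ on coefficients is preserved under
multiplication by a convergent series, and a shift of the index does not change
the upper limit. So we may remove the elementary factor. \eop

Two examples illustrate (\ref{xi}). For the right-handed trefoil, the
eigenvalues satisfy $e^\ell=-e^{3u}$, so $\ell=3s_*$ and $S=p^2/(6-\ep)$. The
zeros are $v=i\pi j/3$ with $j\equiv\pm1\pmod6$, and
\[
\frac{\xi_v}{4\pi^2}=-\frac{j^2}{24(6n-1)} .
\]
These are the familiar Chern--Simons invariants of $\Sigma(2,3,6n-1)$.

For the figure-eight knot, $\cosh\ell=\cosh2u-\cosh u-1$. The smallest zeros are
$\pm v$, with $v=\log\frac{3+\sqrt5}2$. There
$s_*=\ell^2/(5\sqrt5)+O(\ell^4)$, and
\[
\xi_v=\frac{v^2}{4n}+\frac{\sqrt5\,v^3}{600\,n^3}+O(n^{-5}).
\]
Although the theorem is claimed only for large $|n|$, at $|n|=2$ these two terms
give $|\xi_v|/4\pi^2\approx0.00294$. This is the size of the leading singularity
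found numerically in \cite{Wh,CDGG}.

\section{Proof of Lemma \ref{flat}}

It is known that a simple Alexander root gives rise to irreducible
representations \cite{HPS}, and that non-degenerate critical points of such
state sums solve gluing equations \cite{DG}. Our critical point is near a
degenerate one, so we construct the representation directly. The triangular
matrices we use are of the kind introduced by Kashaev and Reshetikhin
\cite{KR}.

In this section everything is evaluated at the critical point, with
$x=e^{v+s_*}$. The critical equations are
\[
y_\tau=\frac{\partial G}{\partial r_\tau},\qquad
r_\tau=(\partial_sG-\ell)\,\frac{\partial\sigma}{\partial y_\tau}.
\]

{\it Eigenvectors.} We have $D=0$ and $\partial_sD\neq0$. So the adjugate of
$1-M$ has rank one. Write it as $h\,z_0^T$, holomorphically in $(p,\ep)$. Then
$Mh=h$ and $z_0^TM=z_0^T$, and $\partial D=-z_0^T(\partial M)h$ for every
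derivative $\partial$. Put $z=z_0(\partial_sG-\ell)/\partial_sD$.

Cut $e_0$ into a piece $e_{\rm in}$ entering the braid and a piece $e_{\rm out}$
leaving it. Set $z_{\rm in}=h_{\rm out}=0$, and define $z_{\rm out}$ and
$h_{\rm in}$ so that at every crossing
\begin{equation}\label{eig}
\begin{array}{ll}
z_3=\omega_{13}z_1,\qquad&z_4=\omega_{14}z_1+\omega_{24}z_2,\\
h_2=\omega_{24}h_4,&h_1=\omega_{13}h_3+\omega_{14}h_4 .
\end{array}
\end{equation}
The second critical equation now reads $r_\tau=z_e\omega_\tau h_{e'}$, for every
arrow $\tau:e\to e'$.

We also have $z^T(\partial_sM)h=\ell-\partial_sG$. Therefore
$\ell=\partial_sG+\sum_\tau r_\tau\,\partial_s\log\omega^0_\tau$. Each crossing
contributes
\[
\nu r_{13}-\log\frac{1-x^\nu e^{-\nu(r_{24}+r_{14})}}{1-x^\nu e^{-\nu r_{24}}}
=-\frac{\partial G}{\partial r_{24}}=-y_{24}
\]
to this sum. Hence
\begin{equation}\label{long}
e^{-\ell}=\prod_{\rm crossings}\omega_{24}.
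\end{equation}

{\it The matrices.} For each segment put
\[
r_e=z_eh_e,\quad Q_e=e^{-r_e},\quad f_e=-E(r_e)z_e,\quad g_e=(1-xQ_e)h_e .
\]
Then $f_eh_e=Q_e-1$, and $1-xQ_e\neq0$ because $r_e$ is small. Define
\[
U_e=\begin{pmatrix}xQ_e&g_e\\0&1\end{pmatrix},\qquad
V_e=\begin{pmatrix}1&0\\-f_e&Q_e\end{pmatrix},\qquad
{\bf h}_e=\begin{pmatrix}h_e\\1\end{pmatrix}.
\]
Both matrices fix ${\bf h}_e$. We claim that at a crossing of sign $\nu$,
\begin{gather}
U_1^\nu U_2^\nu=U_4^\nu U_3^\nu,\qquad V_1^\nu U_2^\nu=U_4^\nu V_3^\nu,\qquad
V_1^\nu V_2^\nu=V_4^\nu V_3^\nu,\label{rel}\\
U_2^\nu{\bf h}_3={\bf h}_1,\qquad V_3^\nu{\bf h}_2=\omega_{24}{\bf h}_4 .
\label{tr}
\end{gather}
The substitution $(x,\br,z)\mapsto(x^{-1},-\br,-z)$ exchanges the equations at
the two kinds of crossing, and inverts $U_e$ and $V_e$. So we may take $\nu=1$.

By (\ref{eig}), $r_1=r_{13}+r_{14}$, $r_2=r_{24}$, $r_3=r_{13}$ and
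$r_4=r_{24}+r_{14}$. The first critical equation gives
\[
\omega_{13}=xQ_2\frac{E(r_1)}{E(r_3)},\quad
\omega_{14}=(1-xQ_4)\frac{E(r_1)}{E(r_{14})},\quad
\omega_{24}=Q_3\frac{1-xQ_4}{1-xQ_2}.
\]
So the equations for $z_3$, $h_2$ and $r_{14}$ become
\begin{equation}\label{a}
f_3=xQ_2f_1,\qquad g_2=Q_3g_4,\qquad Q_1/Q_3=Q_4/Q_2=1+f_1g_4 .
\end{equation}
These are the entries of $V_1U_2=U_4V_3$. They imply $f_3g_4=x(Q_4-Q_2)$, and
hence $\omega_{24}=Q_3-f_3h_2$. This gives the second equation of (\ref{tr}).
The remaining assertions amount to
\begin{align}
h_1&=xQ_2h_3+g_2,\label{b}\\
g_1+xQ_1g_2&=g_4+xQ_4g_3,\label{c}\\
f_1+Q_1f_2&=f_4+Q_4f_3.\label{d}
\end{align}

For (\ref{b}), suppose that $z_1\neq0$ and multiply by $f_1$. By (\ref{a}), both
sides become $Q_1-1$. If $z_1=0$, then $r_{13}=r_{14}=0$, and (\ref{b}) is the
equation for $h_1$ in (\ref{eig}).

By (\ref{a}) and (\ref{b}), the two sides of (\ref{c}) differ by
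$h_3\bigl(x(Q_2-Q_4)+f_3g_4\bigr)$, which is zero.

For (\ref{d}), suppose that $h_4\neq0$ and multiply by $g_4$. Using (\ref{a})
and $f_eg_e=(Q_e-1)(1-xQ_e)$, both sides become $(1+x)Q_4-1-xQ_2Q_4$. If
$h_4=0$, then $r_{14}=r_{24}=0$. The equation for $z_4$ then reads
$f_4=(1-x)f_1+Q_1f_2$, and $f_3=xf_1$. This proves the claim.

{\it Closing up.} By (\ref{rel}), the product of the $U_e$ from left to right
across the braid is the same at every height. So is the product of the $V_e$.
The last $m-1$ factors agree at the top and the bottom, so
$U_{\rm in}=U_{\rm out}$ and $V_{\rm in}=V_{\rm out}$. Hence
$h_{\rm in}=z_{\rm out}=0$. Both halves of $e_0$ thus carry
$U={\rm diag}(x,1)$, $V=1$ and ${\bf h}=(0,1)^T$.

{\it The representation.} Place a base point in each region of the diagram. The
fundamental groupoid of the knot complement is generated by the paths which
cross a segment $e$ from its left to its right, above or below it. Assign $U_e$
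and $V_e$ to these. At each crossing there are three relations, given by paths
passing above, between and below the two strands. They are exactly (\ref{rel}).
We obtain a representation in $GL(2,\C)$, in which the meridian of $e$ is
$U_eV_e^{-1}$. It has determinant $x$ and fixes ${\bf h}_e$.

Follow a parallel of $K$, keeping to the right of the strand at positive
crossings and to its left at negative ones. Changing sides does not affect
${\bf h}_e$. Along an overpass the parallel has matrix $U_2^\nu$, and along an
underpass it has matrix $V_3^{-\nu}$. By (\ref{tr}) and (\ref{long}), it
multiplies ${\bf h}_{e_0}$ by $\prod\omega_{24}^{-1}=e^\ell$. So does $\lambda$,
because $\mu$ fixes that vector. Also $\lambda$ is diagonal, because it commutes
with $\mu={\rm diag}(x,1)$ and $x\neq1$.

Finally, multiply by the character $\mu\mapsto e^{-(v+s_*)/2}$ to land in
$SL(2,\C)$. When $p=0$ we have $\br=0$ and $\ell=0$, so $z=0$ and every $V_e=1$.
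The representation is then upper triangular. \eop

\section{Conclusions}

The highest order of a cabling expansion is the Alexander polynomial. For the
$sl(2)$ invariants, we have seen how the lower orders perturb it. After surgery,
each simple root moves to the Chern--Simons invariant of a flat connection, and
these numbers govern the growth of the finite type invariants.

Several things remain unproved. The residue $C_v$ should be a fixed multiple of
the inverse square root of the adjoint Reidemeister torsion of $\rho_v$; we have
computed it only to leading order in $1/n$. At a repeated root the first step of
section 5 still applies, but the singularities in the small disc are not
identified.

The main problem is to leave the rectangle. Our estimates use only a small
neighbourhood of the origin in the variables $\br$ and $\by$, so they reach only
the connections which lie near abelian ones. In particular they find no
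singularity when $\Delta=1$, and they do not reach the hyperbolic structure of
$Y_n$. For that, the function $G$ would have to be studied on all of its sheets.

\end{document}
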